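\documentclass[pre,aps,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\capa}{\mathrm{cap}}

\begin{document}

\title{Exact nucleation times in the 2D Ising model at low temperature and weak field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed formula is derived for the nucleation time of the two-dimensional Ising model with Metropolis spin-flip dynamics. It contains no fitted parameters and no quantities taken from simulations. Its relative error is proved to vanish when the temperature and the field $h$ go to zero together, in systems whose size is subexponential in the inverse temperature $\beta$. The critical droplet diverges in this limit, and $\beta h$ is arbitrary. The master equation for the cluster size is replaced by one for the two side lengths of the droplet, which is solved exactly. The formula contains the known zero-temperature prefactor, resolves its singularities at integer $2J/h$, and gives a prefactor proportional to $h^2$ for $\beta h\to0$.
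\end{abstract}

\maketitle

\section{Introduction}

The lifetime of a metastable phase is set by the rare formation of a critical droplet. The exponential factor in this lifetime follows from thermodynamics, but the prefactor depends on the shape fluctuations of the droplet and on its dynamics. The Ising model in a field that opposes its magnetization is the standard system in which to calculate both.

Brendel, Barkema and van Beijeren \cite{bbb} described nucleation in this model by a master equation for the size of one cluster. They measured the cluster free energies and the interface mobility in equilibrium simulations, and reproduced simulated nucleation times mostly within 20\%. Ryu and Cai \cite{ryu} later tested classical nucleation theory with a logarithmic correction to the free energy, again with a measured attachment rate. Field theory predicts a prefactor proportional to $h^3$ at fixed temperature, with a coefficient that depends on the dynamics \cite{langer,rikvold}. None of these approaches comes with a bound on its error.

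Rigorous results exist in two limits. For $h\to0$ at fixed temperature, the leading order of the logarithm of the lifetime is known \cite{ss}, and so is its exponential distribution \cite{gmv}, but the prefactor is not. For $\beta\to\infty$ at fixed $h$, Neves and Schonmann \cite{ns} found the exponential factor and Bovier and Manzo \cite{bm} found the prefactor, provided $2J/h$ is not an integer. This was extended to large volumes in Ref.~\cite{bhs}. In that limit the critical droplet has a fixed size and a finite number of shapes. Shneidman and Nita \cite{sn} included more shapes by symbolic computation and found a prefactor that is modulated by the field.

Here we let temperature and field vanish together. The critical droplet then becomes arbitrarily large, and for $\beta h\to0$ its shape entropy diverges. We obtain the nucleation time in closed form and prove that the relative error tends to zero. To our knowledge this is the first such result for this model with a diverging critical droplet. It is a low-temperature result and does not cover the temperatures simulated in Ref.~\cite{bbb}.

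Section~\ref{sec:model} defines the model and the limit. In section~\ref{sec:theory} we state the result, introduce a master equation with two coordinates, and solve it. In section~\ref{sec:results} we prove that this master equation gives the nucleation time of the spin system, and we work out the limiting cases.

\section{Detailed description of the model}
\label{sec:model}

The spins $s_i=\pm1$ occupy an $L\times L$ square lattice with periodic boundary conditions, and
\begin{equation}
H=-J\sum_{\langle i,j\rangle}s_is_j+h\sum_i s_i,\qquad J,h>0 .
\end{equation}
Each spin flips at rate $\min[1,e^{-\beta\Delta H}]$, so that time is measured in attempted flips per site. We write
\begin{equation}
K=\beta J,\qquad a=2\beta h,\qquad q=e^{-a},\qquad \ell=\frac{2J}{h},\qquad \eps=e^{-4K}=q^{\ell}.
\end{equation}
The length $\ell$, which need not be an integer, is the side of the critical droplet. A configuration is identified with its set $D$ of down spins. If $p(D)$ is half the number of broken bonds, its Boltzmann weight is
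\begin{equation}
w(D)=\eps^{p(D)}q^{-|D|}=\eps^{\,p(D)-|D|/\ell}.
\end{equation}

The system starts with all spins up, $D=\emptyset$. As in the study of short times in Ref.~\cite{bbb}, nucleation is the first appearance of a supercritical cluster of prescribed size. We take $\tau$ to be the first time at which a nearest-neighbor cluster has at least $2\ell^2$ down spins, and we call the set of such configurations $\mathcal N$.

The symbol $o(1)$ refers to the limit
\begin{equation}
\ell\to\infty,\qquad L\ge4\ell,\qquad \frac{\ln L}{K}\to0. \label{limit}
\end{equation}
No assumption is made on $a=4K/\ell$. It may tend to infinity, to a constant, or to zero as any power of the temperature. In this limit $q$, $1-q$ and every fixed power of $L$ are of the form $\eps^{o(1)}$. The letter $c$ denotes constants that may change from line to line.

\section{Theoretical framework}
\label{sec:theory}

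The main result is that, along every sequence satisfying Eq.~(\ref{limit}),
\begin{equation}
\nu\langle\tau\rangle\to1,\qquad \mathrm{Prob}(\nu\tau>t)\to e^{-t}, \label{main}
\end{equation}
where
\begin{equation}
\nu=L^2\,\frac{8\ell\eps^2(1-q)}{q(3-2q)}\prod_{k=1}^\infty\frac{(1+q^k)^2}{(1-q^k)^4}
\exp\left[-2\,\mathrm{arsinh}\,\frac{q^k}{2\eps}\right]. \label{nu}
\end{equation}

\subsection{nucleation time and capacity}

We use the electrical description of reversible Markov chains \cite{bdh}. Two configurations that differ by one flip are joined by a conductance $\min[w(D),w(D')]$. Let $\capa$ be the effective conductance, or capacity, between $\emptyset$ and $\mathcal N$. Three standard facts are needed.
\begin{itemize}
\item Dirichlet's principle: $\capa$ is the minimum of the energy $\sum\min[w,w'](F-F')^2$ over functions $F$ that equal 0 at $\emptyset$ and 1 on $\mathcal N$.
\item Thomson's principle: $1/\capa$ is the minimum of the dissipation $\sum j^2/\min[w,w']$ over unit currents $j$ from $\emptyset$ to $\mathcal N$.
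\item The mean time spent in $D\notin\mathcal N$ before $\tau$ is at most $w(D)/\capa$. The time spent in $\emptyset$ is exponentially distributed with mean $1/\capa$.
\end{itemize}

The broken bonds determine $D$ up to a global flip, so
\begin{equation}
\#\{D:p(D)=p\}\le2(2L^2)^{2p}. \label{crude}
\end{equation}
Now let $|D|\le2\ell^2$, and let $D$ meet $m$ columns and $n$ rows. If $m=L$, at most $\ell/2$ columns are full, and each of the others contains two broken bonds. The case $n=L$ is the same. Hence
\begin{equation}
p\ge3\ell\quad\text{if }\max(m,n)=L,\qquad\quad p\ge m+n\ge2\sqrt{|D|}\quad\text{otherwise}. \label{iso}
\end{equation}
In both cases $|D|/\ell\le p/\sqrt2$. Applied to each cluster, this gives $w(D)\le\eps^{p(D)/4}$ for $D\notin\mathcal N$. By Eq.~(\ref{crude}), the nonempty $D\notin\mathcal N$ have total weight $o(1)$. The mean time spent outside $\emptyset$ is therefore $o(1/\capa)$, and Eq.~(\ref{main}) follows once we show that $\capa/\nu\to1$.

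\subsection{master equation for the side lengths}

A cold droplet grows by whole rows and columns \cite{ns}, so its slow variables are its width $m$ and its height $n$. With $x=m-\ell$ and $y=n-\ell$, a full rectangle has weight
\begin{equation}
W(m,n)=\eps^{m+n}q^{-mn}=\eps^\ell e^{axy}.
\end{equation}
We consider the master equation on $\mathbb Z^2$ in which $m$ and $n$ each increase at unit rate, with detailed balance with respect to $W$. In the corresponding network, the bonds from $(m,n)$ to $(m+1,n)$ and to $(m,n+1)$ both have conductance $W(m,n)$. Let $E(f)$ be the energy of a function $f$ on this network. Let $\sigma=1$ for $x+y>0$ and $\sigma=0$ otherwise. The conductance across the saddle is
\begin{equation}
G=\inf\{E(f): f=\sigma\text{ outside a finite set}\}.
\end{equation}

Only a window $Q_s=\{|x|,|y|\le s\}$ matters. Let $G_s$ be the conductance of this window between its lower left and upper right corners. We claim that for large $s$ with $as\ge1$, uniformly in $a$ and $\ell$,
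\begin{equation}
G_s=G\,[1+O(1/s)],\qquad E(\tilde f)=G\,[1+O(1/s)], \label{window}
\end{equation}
for some $\tilde f$ that has values in $[0,1]$ and equals $\sigma$ outside $Q_s$.

A staircase along the diagonal and the trial function $\sigma$ give the rough bounds
\begin{equation}
G_s\ge\eps^\ell e^{-a/4}/4s,\qquad G\le E(\sigma)\le cs\,\eps^\ell e^{a/4}. \label{rough}
\end{equation}
Continued from either corner to infinity, the staircase has resistance at most $c\eps^{-\ell}e^{-a(s-1)^2}$. A trial function of energy at most $2G$ is therefore within $O(1/s)$ of 0 and 1 at the two corners. This gives $G\ge G_s[1-O(1/s)]$.

For the converse, let $f$ be the potential in the window, with values 0 and 1 at the corners. We use a Hardy inequality. If $g_N=0$ and $W_{k+1}\ge e^{1/3}W_k$, then
\[
\sum_{k<N}W_kg_k^2\le c\sum_{k<N}W_k(g_{k+1}-g_k)^2,
\]
because $\sqrt{W_k}|g_k|\le\sum_{i\ge0}e^{-i/6}\sqrt{W_{k+i}}|g_{k+i+1}-g_{k+i}|$. Apply it along each column $x\ge s/3$ up to the top row, and then along the top row to the corner. This bounds $\sum_{x\ge s/3}W(1-f)^2$ by $cG_s$. The region $y\ge s/3$ is treated in the same way, and so is $\sum Wf^2$ over $x\le-s/3$ or $y\le-s/3$. Thus $\sum W(f-\sigma)^2\le cG_s$ over the part of the window outside $Q_{s/3}$.

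Put $\tilde f=(1-\chi)f+\chi\sigma$. Here $\chi$ vanishes on $Q_{s/2}$, equals 1 for $\max(|x|,|y|)\ge s-1$, and changes by at most $3/s$ per step. On bonds where $\sigma$ is constant, $|\nabla\tilde f|\le|\nabla f|+|f-\sigma||\nabla\chi|$. The bonds where $\sigma$ jumps and $\chi$ does not vanish have total conductance at most $cs\,\eps^\ell e^{a/4-a(s-3)^2/4}=O(G_s/s^2)$. Hence $G\le E(\tilde f)\le G_s[1+O(1/s)]$, which proves Eq.~(\ref{window}).

\subsection{exact solution}

We use the notation $(z)_\infty=\prod_{k\ge0}(1-zq^k)$ and $(q)_j=\prod_{k=1}^j(1-q^k)$. For integer $k$, define $\lambda_k\in(0,1)$ by $\lambda_k/(1-\lambda_k^2)=\eps q^k$. Equivalently, $\lambda_k=\exp[-\mathrm{arsinh}(q^{-k}/2\eps)]$. We show that for all $0<q<1$ and $\ell>0$ the conductance $G$ equals
\begin{equation}
G_0=2\eps\,(-q)_\infty^2\prod_{k\ge0}(1-\lambda_k^2)^2\prod_{k\ge1}\lambda_{-k}^2 . \label{G}
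\end{equation}
In this subsection $q$ and $\ell$ are fixed, and constants may depend on them. By Eq.~(\ref{window}) both $G$ and $G_0$ are continuous in $\ell$, so we may take $\ell$ non-integer.

\emph{Series identities.} The function $\vartheta(z)=(-z)_\infty(-q/z)_\infty$ satisfies $\vartheta(qz)=\vartheta(1/z)=\vartheta(z)/z$. Jacobi's triple product reads $(q)_\infty\vartheta(z)=\sum_{N\in\mathbb Z}q^{N(N+1)/2}z^{-N}$ \cite{gr}. Define the entire function $\Phi$ and the series $S$ by
\begin{equation}
\Phi(u,v)=\sum_{j,k\ge0}\frac{q^{(j+k)(j+k+1)/2}u^jv^k}{(q)_j(q)_k},\qquad
S(\xi,\eta)=\sum_{j\ge0}\frac{\xi^j}{(q)_j(-\eta q^{-j})_\infty}=\frac{\Phi(\xi/\eta,1/\eta)}{\vartheta(\eta)}. \label{S}
\end{equation}
The last equality follows from $\vartheta(\eta q^{-j})=\eta^jq^{-j(j+1)/2}\vartheta(\eta)$ and Euler's expansion of $(-q^{j+1}/\eta)_\infty$. Term by term one checks that
\begin{equation}
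S(q\xi,\eta)=S(\xi,\eta)-\xi S(\xi,\eta/q),\qquad S(\xi,q\eta)=S(\xi,\eta)+\eta S(\xi/q,\eta). \label{contig}
\end{equation}

We also need a connection formula, which is obtained by the classical contour method \cite{gr}. Since $1/(uz)_\infty=\sum_j(uz)^j/(q)_j$, integration over a small circle gives
\[
\Phi(u,v)=(q)_\infty\oint\frac{\vartheta(z)}{(uz)_\infty(vz)_\infty}\frac{dz}{2\pi iz}.
\]
On large circles that stay away from the poles, the integrand decays faster than any power. The residues at $z=q^{-k}/u$ and $z=q^{-k}/v$ give
\[
\Phi(u,v)=\vartheta(1/u)S(-1/u,-v/u)+\vartheta(1/v)S(-1/v,-u/v).
\]
Setting $u=\eta$ and $v=-\xi$, and using Eq.~(\ref{S}), we find
\begin{equation}
S(-\eta,-\xi)-S(\xi,\eta)=\frac{\eta\,\vartheta(\xi/\eta)\,\Phi(\eta,-\xi)}{\vartheta(\eta)\vartheta(-\xi)}. \label{connect}
\end{equation}

\emph{A family of solutions.} The current of a potential $f$ is conserved at every site if there is a stream function $\Psi$ with
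\begin{equation}
\begin{aligned}
W(m,n)[f(m+1,n)-f(m,n)]&=\Psi(m,n)-\Psi(m,n-1),\\
W(m,n)[f(m,n+1)-f(m,n)]&=\Psi(m-1,n)-\Psi(m,n).
\end{aligned} \label{stream}
\end{equation}
For complex $\lambda$ put $\zeta=\lambda/(1-\lambda^2)$, $\xi=\zeta q^m/\eps$ and $\eta=\zeta q^n/\eps$, and define
\begin{equation}
U_\lambda(m,n)=\rho(\lambda)(1+\lambda)^m(1-\lambda)^nS(\xi,\eta),\qquad
\rho(\lambda)=\prod_{k\ge1}(1-\lambda_k^2\lambda^2)\prod_{k\le0}\frac{1-\lambda_k^2\lambda^2}{1-\lambda^2}. \label{U}
\end{equation}
By Eq.~(\ref{contig}), the pair $f=U_\lambda$, $\Psi=\lambda WU_\lambda$ solves Eq.~(\ref{stream}).

The even function $\rho$ is a Wiener-Hopf factor. The identity
\[
\eps q^k(1-\lambda^2)+\lambda=\eps q^k(1+\lambda/\lambda_k)(1-\lambda_k\lambda),
\]
applied to each factor of $\vartheta(\pm\zeta/\eps)$, gives
\begin{equation}
\vartheta(\zeta/\eps)\vartheta(-\zeta/\eps)=\frac{\rho(\lambda)\rho(1/\lambda)}{\Pi},\qquad
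b(\lambda)\equiv\frac{\rho(\lambda)}{\vartheta(\zeta/\eps)}=\sqrt\Pi\prod_{k\ge1}\frac{1+\lambda_k\lambda}{1+\lambda_k/\lambda}\prod_{k\le0}\frac{1+\lambda_k\lambda}{\lambda+\lambda_k}.
\end{equation}
Here $\Pi=\prod_{k\ge1}(1-\lambda_k^2)^2\prod_{k\le0}\lambda_k^2$, so that $G_0=\vartheta(1)\Pi/\eps$. From Eq.~(\ref{S}) we obtain
\begin{equation}
U_\lambda(m,n)=b(\lambda)(1+\lambda)^{m-n}(\lambda/\eps)^nq^{n(n-1)/2}\,\Phi\!\left(q^{m-n},\eps q^{-n}(\lambda^{-1}-\lambda)\right). \label{U2}
\end{equation}
Thus $U_\lambda$ is analytic off the interval $[-1,0]$, and $\bar U_\lambda(m,n)\equiv U_{-\lambda}(n,m)$ is analytic off $[0,1]$. Equation~(\ref{connect}) becomes
\begin{equation}
W\,(U_\lambda-\bar U_\lambda)=-G_0\,\zeta\left(\frac{\lambda}{\lambda-1}\right)^m\left(\frac{\lambda}{\lambda+1}\right)^n\frac{\Phi(\eta,-\xi)}{\rho(1/\lambda)}. \label{diff}
\end{equation}
This expression is analytic for $|\lambda|>1$ and equals $G_0/\lambda+O(\lambda^{-2})$ at infinity.

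\emph{The potential.} Define
\begin{equation}
f=\oint_{|\lambda|=2}U_\lambda\frac{d\lambda}{2\pi i\lambda},\qquad
\Psi=W\oint_{|\lambda|=2}U_\lambda\frac{d\lambda}{2\pi i}.
\end{equation}
These functions solve Eq.~(\ref{stream}). Substituting $\lambda\to-\lambda$ and using Eq.~(\ref{diff}), we find
\begin{equation}
f(m,n)=f(n,m),\qquad \Psi(m,n)+\Psi(n,m)=G_0. \label{sym}
\end{equation}
To identify $f$ as the minimizer we need
\begin{equation}
\sum_{m,n}C(m,n)\,[f(m,n)-\sigma(m,n)]^2<\infty, \label{finite}
\end{equation}
where $C$ is the sum of the four conductances at a site. By symmetry we take $m\ge n$. Then $C\le4W$ for $n>\ell$, and $C\le4Wq^n/\eps$ for $n<\ell$.

First let $n>\ell$. Deform the right half of the contour onto the imaginary axis. On the left half write $U=\bar U+(U-\bar U)$, and deform the first term inward and the second outward onto the same axis. By Eq.~(\ref{S}), $U_\lambda\to1$ as $\lambda\to0$ with $\mathrm{Re}\,\lambda\ge0$, and likewise $\bar U_\lambda\to1$ with $\mathrm{Re}\,\lambda\le0$. The two small half circles around the origin together contribute 1, so that
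\[
f=1+\int_{-i\infty}^{i\infty}(U_\lambda-\bar U_\lambda)\frac{d\lambda}{2\pi i\lambda}.
\]
On this axis $|\zeta|\le1/2$, $|\lambda/(\lambda\pm1)|\le1$, $\rho(1/\lambda)\ge\prod_{k\le0}\lambda_k^2$, and $\zeta/\lambda$ is integrable. Equation~(\ref{diff}) gives $|1-f|\le c/W$, and $\sum1/W$ converges over $m,n>\ell$.

Next fix a row $n<\ell$. Along it $W$ decays exponentially in $m$. The contour can be shrunk to a loop around $[-1,0]$ on which $\max|1+\lambda|$ is arbitrarily close to 1. By Eq.~(\ref{U2}), $f$ then grows more slowly than any exponential in $m$, and the row contributes a finite amount.

Finally, for $n\le0$, Eq.~(\ref{U2}) gives
\begin{equation}
|f|+|\Psi|/W\le c\,3^{m-n}(2/\eps)^nq^{n(n-1)/2}. \label{negative}
\end{equation}
Hence $Cf^2\le c\,(9\eps q^{-n})^{m-n}4^n$, which is summable over $m\ge n$ and all sufficiently negative $n$. The sum of $C\sigma$ over these rows is also finite, since $W$ decays as a Gaussian along $x+y=0$. This proves Eq.~(\ref{finite}).

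By Eq.~(\ref{finite}), $f-\sigma$ is a limit in energy of finitely supported functions. By current conservation, $f$ is orthogonal to all such functions with respect to the energy form. Therefore $G=E(f)$, and this equals the total current through the bonds on which $\sigma$ jumps. By Eq.~(\ref{stream}) that current telescopes to the difference of $\Psi$ between the upper left and lower right ends of the line $x+y=0$. At the lower right end $\Psi\to0$ by Eq.~(\ref{negative}). At the upper left end $\Psi\to G_0$ by Eq.~(\ref{sym}). Thus $G=G_0$.

\section{Bounds and results}
\label{sec:results}

Two ingredients connect the network to the spin system: (i) the total weight of the droplets with given side lengths, and (ii) the rate at which a droplet acquires a new row. They lead to the constants
\begin{equation}
Z=(q)_\infty^{-4},\qquad r=q+\frac12\sum_{k\ge1}q^k=\frac{q(3-2q)}{2(1-q)}.
\end{equation}
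We prove that $\capa/\nu_0\to1$, where
\begin{equation}
\nu_0=\frac{2L^2\ell\,\eps\,ZG}{r}. \label{nu0}
\end{equation}
Since $\lambda_k\le\eps q^k$, the first product in Eq.~(\ref{G}) tends to 1. Hence $\nu_0/\nu\to1$, and the main result follows.

We fix a small $\delta>0$ and set $s=\lfloor\delta\ell\rfloor$. The limit (\ref{limit}) is taken first, and $\delta\to0$ afterwards. Since $as\to\infty$, Eqs.~(\ref{window}) and (\ref{rough}) apply. We shall use
\begin{equation}
q^s=\eps^{\delta+o(1)},\qquad G=\eps^{\ell+o(1)},\qquad \nu_0=Z\eps^{\ell+1+o(1)},\qquad 0\le\ln Z\le\frac{2\pi^2}{3a}=o(K\ell).
\end{equation}

\subsection{free energy landscape}

Consider a cluster that does not wrap around the system and has a given $m\times n$ bounding box. A \emph{line} is a row or a column, and a \emph{vacancy} is an up spin in the box. A \emph{gap} is a maximal run of vacancies between two sites of the cluster on one line. If there are $e$ gaps, then $p=m+n+e$, and the weight is $W(m,n)\eps^e$ times a factor $q$ for each vacancy.

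A cluster without gaps is called convex. It is a rectangle with a Young diagram removed from each corner. Since Young diagrams have the generating function $1/(q)_\infty$, the convex clusters have total weight at most $ZW(m,n)$. This corner factor is known from lattice vesicles \cite{po}.

For other shapes we need the following bound. Take the clusters with $e$ gaps in which some $j$ lines together contain at least $M$ vacancies. Their total weight is at most
\begin{equation}
L^{c(e+j)}\,\eps^e\,q^M\,ZW(m,n). \label{count}
\end{equation}

To prove this, note first that filling all row gaps does not increase the number of intervals in any column. Otherwise some column would acquire a maximal interval that consists of filled sites only. Every row of the band through this interval has cluster sites on both sides of the column. The rows just above and just below the band each have cluster sites on at most one side. A path in the cluster that leaves the band must return through the row by which it left, and hence on the same side. The two sides would be disconnected, which is impossible.

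Filling the row gaps and then the column gaps therefore gives a convex cluster with the same box, and at most $e$ gaps are filled. Now delete the $j$ lines from the four corner diagrams of this convex cluster. What remains is again four Young diagrams. The original cluster is determined by these, by the list of filled gaps, and by the positions and lengths of the deleted lines. The last two items allow at most $L^{c(e+j)}$ choices. The original number of vacancies is at least $M$ plus the size of the remaining diagrams. Summing over those diagrams gives Eq.~(\ref{count}).

\subsection{growth of a new row}

We bound the capacity from below by constructing a current. For $(m,n)\in Q_s$, define the \emph{plateau} of an $m\times n$ rectangle as the set of clusters obtained by removing four corner diagrams that each fit in an $s\times s$ square. Its \emph{core} is the subset in which they fit in a square of side $s-1$. Young diagrams with a row of length $k$ carry a fraction $q^k$ of the total weight of all diagrams. The core therefore has weight $ZW(m,n)[1-o(1)]$.

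On a plateau, the four corners evolve as independent exclusion processes on a segment, with hopping rates 1 and $q$. The spectral gap of such a process is at least $(1-\sqrt q)^2$, for any length and particle number \cite{ll}. This exceeds $L^{-2}$. It follows that any sources $\mu(D)$ with zero sum can be balanced by a current inside the plateau, with dissipation at most
\begin{equation}
L^2\sum_D\mu(D)^2/w(D). \label{relax}
\end{equation}

Take the optimal unit current in the window. Let $j$ be its value on the bond from $(m,n)$ to $(m,n+1)$; horizontal bonds are treated in the same way. Divide $j$ equally over the $L^2$ positions of the rectangle and over its top and bottom sides. Divide it further over the clusters $D$ of the core in proportion to $w(D)$.

From $D$ the current follows a random path. One spin is attached to the chosen side, uniformly among the $m-4s$ central columns. The new row is extended to the left or to the right with equal probability until it has length $s$. It is then completed in a fixed order until it covers the old border row of $D$. The end point lies in a plateau of size $m\times(n+1)$. It determines $D$, and its weight is at least $\eps^{3\delta+o(1)}w(D)$.

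The first step has conductance $\eps w(D)/q$, and the step from length $k$ to $k+1$ has conductance $\eps w(D)q^{-k}$. Each first step has probability $1/(m-4s)$. Each step with $1\le k<s$ has probability at most $1/[2(m-4s)]$. The steps up to length $s$ therefore dissipate at most
\begin{equation}
\frac{r}{(m-4s)\,\eps\,w(D)}
\end{equation}
per unit current squared. Thus $\eps/r$ acts as the rate of row formation per unit length. It takes the place of the measured interface mobility of Ref.~\cite{bbb}.

These short steps are disjoint for different $D$, sides and bonds, because the new row is the only line with at most $s$ spins. Their total dissipation is at most
\begin{equation}
\frac{[1+O(\delta)]\,r}{2L^2\ell\eps Z}\sum_{\rm bonds}\frac{j^2}{W}
=\frac{[1+O(\delta)]\,r}{2L^2\ell\eps ZG_s}=\frac{1+O(\delta)}{\nu_0}. \label{mainflow}
\end{equation}

Three further currents complete the construction. Each dissipates $o(1/\nu_0)$. Overlaps between their pieces cost at most a power of $L$.
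\begin{enumerate}
\item The steps beyond length $s$ dissipate at most $L^cq^s/(\eps ZG)$.
\item On each plateau, the incoming and outgoing currents have equal totals but different distributions. By Eq.~(\ref{relax}) they can be balanced with total dissipation at most $\eps^{-3\delta-o(1)}/(ZG)$.
\item At the two corners of the window we collect the current in the full rectangles, again by Eq.~(\ref{relax}). We connect the small rectangle to $\emptyset$, and the large one to $\mathcal N$, by removing or adding lines one spin at a time. The value of $W$ increases along both routes, and an incomplete line costs at most a factor $\eps$. The dissipation is at most $L^c\eps^{-\ell-1}e^{-a(s-1)^2}$. This is $o(1/\nu_0)$ because $as^2$ is of order $\delta^2K\ell$, whereas $\ln Z=o(K\ell)$.
\end{enumerate}
The square root of the dissipation is a norm, so Thomson's principle gives
\begin{equation}
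\capa\ge[1-O(\delta)]\,\nu_0. \label{lower}
\end{equation}

\subsection{nucleation rates}

For the opposite bound we need a trial function on all configurations. Let $r_0=0$ and $r_k=q+\frac12\sum_{i=1}^{k-1}q^i$, so that $r_s=r[1-o(1)]$. Put $\psi(k)=r_k/r_s$ for $k\le s$ and $\psi(k)=1$ for $k>s$. Define an effective width and height by
\begin{equation}
\tilde m(D)=\sum_{\rm columns}\psi(k),\qquad \tilde n(D)=\sum_{\rm rows}\psi(k),
\end{equation}
where $k$ is the number of down spins on the line. The trial function is $F(D)=\tilde f(\tilde m,\tilde n)$, with $\tilde f$ from Eq.~(\ref{window}) interpolated bilinearly. A line is called \emph{short} if $1\le k\le s$.

The function $\psi$ is concave, so $k\le s\psi(k)$ on short lines. Counting separately the spins that lie on a short line and those that do not, we get
\begin{equation}
|D|\le\tfrac14(\tilde m+\tilde n)^2+s(\tilde m+\tilde n). \label{area}
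\end{equation}
It follows that $F=1$ on $\mathcal N$. Clearly $F(\emptyset)=0$. We now estimate the energy of $F$ in three steps.

\emph{Macroscopic deviations.} Only configurations in which some flip changes $F$ contribute. They satisfy $|\tilde m+\tilde n-2\ell|\le3s$. By Eqs.~(\ref{area}) and (\ref{iso}) they have $|D|\le[1+O(\delta)]\ell^2$ and $p\ge2\ell-3s$.

Those with $p-|D|/\ell\ge\ell+\delta p$ have total weight at most $\eps^{\ell+\delta\ell/2}$, by Eq.~(\ref{crude}). Their flips contribute $o(\nu_0)$. All the others have
\begin{equation}
p=[2+O(\delta)]\ell,\qquad |D|=[1+O(\delta)]\ell^2,
\end{equation}
and by Eq.~(\ref{iso}) they do not wrap around the system.

A cluster with half-perimeter $p_i$ has at most $p_i^2/4$ spins. Hence $|D|\le p\max_ip_i/4$, so there is one main cluster, and the rest of $D$ has half-perimeter $P=O(\delta)\ell$. The box of the main cluster satisfies $m+n\le p$ and $mn\ge[1-O(\delta)]\ell^2$. Therefore $m,n=[1+O(\sqrt\delta)]\ell$, and the box contains $O(\delta)\ell^2$ vacancies. The number $e$ of gaps and the number $t$ of short lines of the main cluster are both $O(\delta)\ell$.

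\emph{Two or more defects.} Define the defect number $d=P+e+t$, with one exception. If $P=e=0$ and there is a single short line that is not on the border of the box, set $d=2$.

The rest of $D$ has at most $P^2/4$ spins. By Eq.~(\ref{crude}) its total weight is at most $L^{cP}\eps^{[1-O(\delta)]P}$. The $t$ short lines contain at least $[1-O(\sqrt\delta)]t\ell$ vacancies. In the exceptional case, convexity forces each vacancy on the short line to have a vacant neighbor on an adjacent line. Three lines then contain $2[1-O(\sqrt\delta)]\ell$ vacancies. By Eq.~(\ref{count}), the configurations with given $m$, $n$ and $d$ have total weight at most
\begin{equation}
L^{c(d+1)}\,\eps^{[1-O(\sqrt\delta)]d}\,ZW(m,n). \label{defects}
\end{equation}

We have $|\tilde m-m|+|\tilde n-n|\le d$. A flip therefore changes $F$ by at most twice the largest increment of $\tilde f$ on a bond within distance $d+3$ of $(m,n)$. In this region $W$ changes by a factor $\eps^{O(\sqrt\delta)}$ per step, and on every bond $W(\nabla\tilde f)^2\le E(\tilde f)$. Hence
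\[
W(m,n)(\Delta F)^2\le4\,\eps^{-O(\sqrt\delta)(d+3)}E(\tilde f).
\]
The conductance of a flip is at most the weight of either of its two configurations. Summing Eq.~(\ref{defects}), we find that flips to or from configurations with $d\ge2$ contribute at most $\eps^{2-O(\sqrt\delta)}ZG$. This is $o(\nu_0)$.

\emph{The main contribution.} There remain the flips that change $F$ and have $d\le1$ on both sides. Since $F$ changes, the larger configuration has a short line through the flipped site. Any additional cluster would give $P\ge2$. The larger configuration is therefore a convex cluster with exactly one short line, which lies on the border. Say it is the top row.

No column is short, so this row rests entirely on a convex cluster $D_0$. Let the box of $D_0$ be $m\times n$. The flipped site is an end of the row, since otherwise the smaller configuration would have both a gap and a short line. If the row grows from $k$ to $k+1$ spins, then
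\[
\Delta F=[\psi(k+1)-\psi(k)]\,\nabla\tilde f,\qquad \nabla\tilde f=\tilde f(m,n+1)-\tilde f(m,n).
\]
There are at most $m$ such flips for $k=0$, and at most $2m$ for each $k\ge1$. For given $D_0$ and side, they contribute at most
\begin{equation}
m\eps\,w(D_0)(\nabla\tilde f)^2\left\{\frac{\psi(1)^2}{q}+2\sum_{k=1}^{s-1}\frac{[\psi(k+1)-\psi(k)]^2}{q^k}\right\}
=\frac{m\eps\,w(D_0)}{r_s}(\nabla\tilde f)^2 .
\end{equation}
We sum over the convex shapes, whose weight is at most $ZW(m,n)$, over $L^2$ positions, over two sides, and over all bonds of the network. Dirichlet's principle gives
\begin{equation}
\capa\le[1+O(\sqrt\delta)]\,\frac{2L^2\ell\eps Z}{r}E(\tilde f)=[1+O(\sqrt\delta)]\,\nu_0 .
\end{equation}
Together with Eq.~(\ref{lower}), and letting $\delta\to0$, this completes the proof of Eqs.~(\ref{main}) and (\ref{nu}).

\subsection{limiting behavior}

Let $\theta$ be the fractional part of $\ell$. For real $v$, define $\lambda\in(0,1)$ by $\lambda/(1-\lambda^2)=e^{-v}$. Put $\omega(v)=-2\ln(1-\lambda^2)$ for $v\ge0$ and $\omega(v)=-2\ln\lambda$ for $v\le0$. Inserting $\lambda_k=\eps q^k(1-\lambda_k^2)$ for $-\ell\le k<0$ into Eq.~(\ref{G}), we obtain
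\begin{equation}
G=\eps^\ell\kappa,\qquad
\kappa=2(-q)_\infty^2\,q^{\theta(1-\theta)}\exp\Big[-\sum_{k\in\mathbb Z}\omega\big(a(k+\theta)\big)\Big].
\end{equation}
The factor $\kappa$ describes the modulation of the rate by the lattice.

For $\beta h\to\infty$ we have $Z\to1$ and $r\simeq3q/2$, and only two terms of the sum survive:
\begin{equation}
\nu\simeq\frac83L^2\ell\,e^{-\beta\Gamma}\,e^{-\omega(a\theta)-\omega(a\theta-a)}. \label{strong}
\end{equation}
Here $\Gamma$ is the energy of a $\lfloor\ell\rfloor\times(\lfloor\ell\rfloor+1)$ rectangle with one attached spin. If $a\theta$ and $a(1-\theta)$ both diverge, the last factor tends to 1. We then recover the large-$\ell$ form of the result of Bovier and Manzo \cite{bm}. At integer $\ell$, which their theorem excludes, the last factor tends to $(3-\sqrt5)/2$. Equation~(\ref{strong}) gives the full crossover between these cases.

For $\beta h\to0$ the sum is a Riemann sum. The function $\omega$ is continuous and decays exponentially, and its derivative has bounded variation. The sum therefore equals $a^{-1}\int\omega\,dv+O(a)$. An integration by parts gives
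\[
\int_{-\infty}^{\infty}\omega\,dv=-2\int_0^1\ln(1-\lambda^2)\frac{d\lambda}{\lambda}=\frac{\pi^2}{6}.
\]
We use the classical asymptotic form $(q)_\infty=\sqrt{2\pi/a}\,e^{-\pi^2/6a}[1+O(a)]$, which also implies $2(-q)_\infty^2=e^{\pi^2/6a}[1+O(a)]$. Thus $\kappa=1+O(a)$. With $r\simeq1/(2a)$, Eq.~(\ref{nu0}) becomes
\begin{equation}
\nu\simeq\frac{16}{\pi^2}L^2\,\beta J\,(\beta h)^2e^{-4\beta J}\exp\left[-\frac{8(\beta J)^2-\pi^2/3}{\beta h}\right]. \label{weak}
\end{equation}
The term $\pi^2/3$ is the entropy of the four corners. The zero-temperature formula lacks this term, so it is wrong here by a diverging factor.

\section{Discussion}
\label{sec:disc}

We have shown that at low temperature the nucleation time of the two-dimensional Ising model can be calculated without any measured input, with a relative error that provably vanishes. As in Ref.~\cite{bbb}, the rate is the conductance of a reduced network. The network used here is planar, with the two side lengths as coordinates, and it has an exact solution. The reduction needs no assumption about independent clusters, circular shapes or the absence of memory. Splitting and merging of clusters, holes and overhangs are all included in the bounds.

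The result has the following limitations.

\begin{itemize}
\item It is asymptotic, and we have not estimated how fast the error decays. It makes no claim for the range $0.51\le\beta J\le0.60$ of Ref.~\cite{bbb}, where the equilibrium density of defects is not small.

\item The limit (\ref{limit}) excludes $h\to0$ at fixed temperature. The power $h^2$ in Eq.~(\ref{weak}) therefore does not contradict the power $h^3$ predicted there \cite{rikvold}. Heuristically, the difference arises because the sides of our critical droplet are smooth and advance one row at a time. We expect a crossover near $\ell\sim e^{2\beta J}$, where they become rough, but we have not derived it.

\item The system must be small enough that the metastable phase is usually free of down spins. Much larger systems would need an additional argument, such as that of Ref.~\cite{bhs}.

\item The time $\tau$ ends when a cluster reaches about twice the critical area. We have not analyzed the subsequent growth to the stable phase.
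\end{itemize}

A sharp prefactor at fixed temperature remains open. It would require control over the relaxation of a rough droplet boundary, in place of the spectral gap used in Eq.~(\ref{relax}). The recent proof of polynomial mixing for Ising interfaces \cite{gg} may provide a starting point.

\begin{thebibliography}{99}

\bibitem{bbb} K. Brendel, G. T. Barkema and H. van Beijeren, arXiv:cond-mat/0308401; Phys. Rev. E {\bf 71}, 031601 (2005).

\bibitem{ryu} S. Ryu and W. Cai, Phys. Rev. E {\bf 81}, 030601(R) (2010); {\bf 82}, 011603 (2010).

\bibitem{langer} J. S. Langer, Ann. Phys. (N.Y.) {\bf 54}, 258 (1969); N. J. G\"unther, D. A. Nicole and D. J. Wallace, J. Phys. A {\bf 13}, 1755 (1980).

\bibitem{rikvold} P. A. Rikvold, H. Tomita, S. Miyashita and S. W. Sides, Phys. Rev. E {\bf 49}, 5080 (1994).

\bibitem{ss} R. H. Schonmann and S. B. Shlosman, Commun. Math. Phys. {\bf 194}, 389 (1998).

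\bibitem{gmv} A. Gaudilli\`ere, P. Milanesi and M. E. Vares, J. Stat. Phys. {\bf 179}, 263 (2020).

\bibitem{ns} E. J. Neves and R. H. Schonmann, Commun. Math. Phys. {\bf 137}, 209 (1991).

\bibitem{bm} A. Bovier and F. Manzo, J. Stat. Phys. {\bf 107}, 757 (2002).

\bibitem{bhs} A. Bovier, F. den Hollander and C. Spitoni, Ann. Probab. {\bf 38}, 661 (2010).

\bibitem{sn} V. A. Shneidman and G. M. Nita, Phys. Rev. Lett. {\bf 89}, 025701 (2002); Phys. Rev. E {\bf 68}, 021605 (2003).

\bibitem{bdh} A. Bovier and F. den Hollander, {\it Metastability: A Potential-Theoretic Approach} (Springer, Cham, 2015), Chap.~7.

\bibitem{gr} G. Gasper and M. Rahman, {\it Basic Hypergeometric Series}, 2nd ed. (Cambridge University Press, Cambridge, 2004), Chaps.~1 and 4.

\bibitem{po} T. Prellberg and A. L. Owczarek, Commun. Math. Phys. {\bf 201}, 493 (1999).

\bibitem{ll} C. Labb\'e and H. Lacoin, Ann. Probab. {\bf 47}, 1541 (2019), arXiv:1610.07383, Theorem 2. For rates 1 and $q$ on $N$ sites, the gap is $(1-\sqrt q)^2+4\sqrt q\,\sin^2(\pi/2N)$.

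\bibitem{gg} S. Ganguly and R. Gheissari, arXiv:2611.31180 (2026).

\end{thebibliography}
\end{document}
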